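\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ip}[2]{\left(#1\,\middle|\,#2\right)}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[3D Hall-MHD Equations without Magnetic Diffusion]
{Global Stability and Decay for the 3D Hall-MHD Equations without Magnetic Diffusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Without magnetic diffusion the Hall-MHD equations lose a derivative, and they are ill-posed near the zero magnetic field even when the fluid is viscous. We prove that for the viscous system on $\R^3$ every nonzero uniform magnetic field is globally stable. Small, smooth, localized perturbations generate unique global solutions, with no symmetry or structural condition on the data. The perturbations decay like $t^{-1}$ in $L^\infty$ and at the optimal rate $t^{-1/4}$ in $L^2$, and the limit of vanishing resistivity holds uniformly in time. The proof uses a hierarchy of time-weighted anisotropic functionals built around one quantity with improved decay, a structure also seen in the work of Shen, Wu and Zhu on the anisotropic Navier--Stokes equations. For the perturbation $b$ of the field $e_3$, that quantity is $\curl b-x_3b/(1+t)$. It is a factor of both the Hall and the Lorentz nonlinearity.
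\end{abstract}

\maketitle

\section{Introduction}

The Hall-MHD equations describe a plasma on scales at which ions and electrons no longer move together. They go back to Lighthill \cite{Li} and are a basic model in the study of magnetic reconnection; see \cite{ADFL} for a derivation. We study the Cauchy problem for
\begin{equation}\label{HMHD}
\begin{cases}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u+(\curl B)\times B,\qquad (t,x)\in\R^+\times\R^3,\\
\partial_tB+\curl\big((\curl B)\times B\big)=\curl(u\times B)+\eta\Delta B,\\
\dv u=\dv B=0.
\end{cases}
\end{equation}
Here $u$ is the velocity, $B$ the magnetic field, $p$ the pressure and $\nu>0$ the viscosity. Our concern is the non-resistive case $\eta=0$. We keep $\eta\ge0$ as a parameter because all our estimates are uniform in it. Write
$$
B=e_3+b,\qquad V=(u,b),\qquad J=\curl b,\qquad \omega=\curl u,
$$
and let $\PP$ be the Leray projector. Then \eqref{HMHD} becomes
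\begin{equation}\label{sys}
\begin{cases}
\partial_tu=\nu\Delta u+\partial_3b+\PP G_1, & G_1=J\times b-\omega\times u,\\
\partial_tb=\eta\Delta b+\partial_3u-\partial_3\curl b+\curl G_2,\quad & G_2=u\times b-J\times b,\\
\dv u=\dv b=0, & V|_{t=0}=V_0=(u_0,b_0).
\end{cases}
\end{equation}

The two neighbouring systems, with resistivity or without the Hall term, have both been studied at length. For $\eta>0$, Chae, Degond and Liu \cite{CDL} constructed local smooth solutions of \eqref{HMHD}, and global ones for small data. Decay rates were obtained in \cite{CS} and critical spaces were treated in \cite{DT}. In these works the Hall term is absorbed by the magnetic diffusion, so the size of the data must shrink with $\eta$. Local well-posedness survives with the diffusion $(-\Delta)^\alpha B$ for $\alpha>\frac12$ \cite{CWW}. If instead $\eta=0$ and the Hall term is dropped, global solutions near a uniform field were constructed by Lin, Xu and Zhang \cite{LXZ} in two dimensions. In three dimensions they are due to Xu and Zhang \cite{XZ}, Abidi and Zhang \cite{AZ}, and Deng and Zhang \cite{DZ}.

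With the Hall term and $\eta=0$, the induction equation is a quasilinear dispersive equation of second order. Chae and Weng \cite{CW} showed that the system is not globally well-posed in Sobolev spaces. Jeong and Oh \cite{JO1} proved ill-posedness near degenerate stationary fields, including $B=0$, with or without viscosity. The closest positive result is also due to Jeong and Oh \cite{JO2}. They proved \emph{local} well-posedness near a nonzero uniform field, for possibly large perturbations, for electron MHD, which is the induction equation with $u=0$. To our knowledge, it has remained open whether general small localized perturbations of a uniform field give global smooth solutions of \eqref{HMHD} on $\R^3$ when $\eta=0$.

The purpose of this paper is to prove that they do. Our estimates are organized like those in the work of Shen, Wu and Zhu \cite{SWZ} on the two-dimensional Navier--Stokes equations with fractional horizontal dissipation. There the dissipation degenerates on a line of frequencies and the top-order energy estimate does not close by itself. They close it with a hierarchy of negative-order and time-weighted functionals, in which the component $u_2$ is estimated through its own equation and decays faster than the full solution. Improved decay of one component also appears in \cite{XZ2,WWZ}. Two new difficulties arise for \eqref{sys}.

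\begin{enumerate}
\item[$\bullet$] \textit{Loss of a derivative at top order.}
In the $H^N$ estimate the Hall term leaves integrals of the form
$$
\int_{\R^3}\nabla b\;\nabla^{N+1}b\;\nabla^Nb\dd x ,
$$
which the viscosity does not control. Linear waves of positive helicity travel up the field and those of negative helicity travel down. The helicity weighted by an increasing function $F(x_3)$ is therefore almost monotone, and it gains half a derivative with density $F'$. This absorbs the loss if $F$ is small and $F'$ dominates $|\nabla b|$. To use this for all time we shall prove
\begin{equation}\label{goal}
|\nabla b(t,x)|\lesssim\frac{\epsilon}{1+t}\Big(1+\frac{|x_3|}{1+t}\Big)^{-\frac32},
\end{equation}
with no loss in the power of $t$.

\item[$\bullet$] \textit{Slow decay of the magnetic field.}
The linearized system damps $b$ at a rate comparable to $\min\{|\xi|^2,\xi_3^2/|\xi|^2\}$, which vanishes on the plane $\xi_3=0$. Thus $\|b\|_{L^2}$ decays only like $t^{-1/4}$, and a general quadratic term decays like $t^{-1/2}$ in $L^1$. This is far too slow for \eqref{goal}, and no Cartesian component of $b$ is better. However, a wave with small $\xi_3$ travels along the field with a velocity close to its eigenvalue $\pm|\xi|$ for $\curl$. This suggests the unknown
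$$
Lb,\qquad L=x_3-(1+t)\curl .
$$
We shall show that $Lb/(1+t)$ decays like $t^{-3/4}$. Its role resembles that of $u_2$ in \cite{SWZ}, because for every vector field $f$
\begin{equation}\label{null}
(1+t)\,(\curl f)\times f=-Lf\times f,\qquad x_3\,(\curl f)\times f=(\curl f)\times Lf .
\end{equation}
These identities also give an $H^{-1}$ estimate for $Lb$ with no loss of derivatives. They improve the decay of the nonlinearity in $L^1$ to about $t^{-1}$, which is still borderline. We gain the remaining small power by replacing $L^1(\R^3)$ with an anisotropic space.
\end{enumerate}

Several tools come from elsewhere. Recovering a derivative by local smoothing is classical for Schr\"odinger equations \cite{Doi,KPV}, and it underlies \cite{JO2}. Our bounded time-dependent weight is in the spirit of Alinhac's ghost weight \cite{Al}. That helical waves with the same eigenvalue of $\curl$ do not interact is well known \cite{Wa}, and expressing such a cancellation through a commuting operator follows \cite{Kl,Ts}. Dispersion was combined with one-directional dissipation for the Boussinesq equations in \cite{WYZ}.

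We now state the result. Below $\jb{x}=(1+|x|^2)^{1/2}$.

\begin{theorem}\label{thm}
There is an absolute integer $N_0$ with the following property. For every $\nu>0$ and every integer $N\ge N_0$ there is $\epsilon_0>0$ such that, if $0\le\eta\le\nu/2$ and $u_0,b_0$ are divergence-free with
\begin{equation}\label{data}
\|V_0\|_{H^N}+\|\jb{x}^3V_0\|_{L^2}\le\epsilon\le\epsilon_0,
\end{equation}
then \eqref{sys} has a unique global solution
$$
V=V^\eta\in C([0,\infty);H^{N-1})\cap L^\infty_{\rm loc}([0,\infty);H^N).
$$
For all $t\ge0$ and $x\in\R^3$ it satisfies
\begin{gather}
\|V(t)\|_{H^{N-1}}\le C\epsilon,\qquad \|V(t)\|_{H^N}\le C\epsilon(1+t)^{C\epsilon},\label{t1}\\
\|b(t)\|_{H^1}\le C\epsilon(1+t)^{-\frac14},\label{t2}\\
\|u(t)\|_{H^1}+\|\partial_3b(t)\|_{H^1}+\Big\|\curl b(t)-\frac{x_3}{1+t}\,b(t)\Big\|_{H^{-1}}\le C\epsilon(1+t)^{-\frac34},\label{t3}\\
\sum_{|\alpha|\le3}|\partial^\alpha V(t,x)|\le\frac{C\epsilon}{1+t}\Big\langle\frac{x_3}{1+t}\Big\rangle^{-\frac32}.\label{t4}
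\end{gather}
Moreover,
\begin{equation}\label{t5}
\sup_{t\ge0}\|V^\eta(t)-V^0(t)\|_{L^2}\le C\epsilon\,\eta^{\frac14},
\end{equation}
and for $\eta=0$
\begin{equation}\label{t6}
\liminf_{t\to\infty}t^{\frac14}\|b(t)\|_{L^2}\ge c\,\Big\|\int_\R b_0(\cdot,x_3)\dd x_3\Big\|_{\dot H^{1/2}(\R^2)}-C\epsilon^2 .
\end{equation}
The constants $\epsilon_0,c,C>0$ depend only on $\nu$ and $N$.
\end{theorem}

\begin{remark}
By rotation and scaling, the theorem covers every nonzero constant field and every positive Hall coefficient. By \eqref{t6}, the rate in \eqref{t2} is attained for $\eta=0$ by all small nonzero multiples of any divergence-free $C_c^\infty$ datum with $\int b_0\dd x_3\not\equiv0$. We have not tried to lower $N_0$. The proof needs $\nu>0$, so it does not cover the inviscid system or electron MHD.
\end{remark}

\paragraph{\textbf{Notations.}}
We write $x=(x_h,x_3)$, $\xi=(\xi_h,\xi_3)$, and use throughout
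$$
\rho=|\xi|,\qquad r=|\xi_h|,\qquad \tau=1+t,\qquad y=\frac{x_3}{\tau},\qquad \varphi=\tau^{-\frac12}\jb{y}^{-\frac34}.
$$
The norm and inner product of $L^2(\R^3)$ are $\|\cdot\|$ and $\ip{\cdot}{\cdot}$. We put $\Lambda=(1-\Delta)^{1/2}$, $\|f\|_{H^s}=\|\Lambda^sf\|$ and $\|f\|_{\dot H^{-1}}=\|\rho^{-1}\widehat f\|$. In the mixed space $L^p_vL^q_h$ the $L^q$ norm in $x_h$ is taken first and then the $L^p$ norm in $x_3$. We set
$$
Z=L^1_vL^{6/5}_h,\qquad |f|_j=\sum_{|\alpha|\le j}|\partial^\alpha f| .
$$
Since $\tau\ge1$, we have $|\jb y^af|_j\approx\jb y^a|f|_j$ uniformly in $t$. A multiplier of order $\ell$ is an operator $p(D)$, possibly matrix valued, with $|\partial^\alpha p(\xi)|\le C_\alpha\jb{\xi}^{\ell-|\alpha|}$ for all $\alpha$. Operators on vector fields act on pairs componentwise. The constants $c$, $C$ and those implicit in $\lesssim$ and $\approx$ never depend on $t$, $\eta$ or the solution.

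Section 2 contains the calculus inequalities, the linear estimates and the local theory for $\eta>0$. The theorem is proved in Section 3.

\section{Preliminaries}

We begin with a standard interpolation inequality between weights and derivatives.

\begin{lemma}\label{interp}
Let $\varpi$ be $\jb x$ or $\jb y$. If $0\le\vartheta\le1$ and $(a,s)=(1-\vartheta)(a_0,s_0)+\vartheta(a_1,s_1)$, then
$$
\|\varpi^af\|_{H^s}\lesssim\|\varpi^{a_0}f\|_{H^{s_0}}^{1-\vartheta}\|\varpi^{a_1}f\|_{H^{s_1}}^{\vartheta}.
$$
\end{lemma}
\begin{proof}
For real $\lambda$, multiplication by $\varpi^{i\lambda}$ is bounded on each $H^s$, with a norm that grows polynomially in $\lambda$ uniformly in $t$. Apply the three lines theorem to $e^{\zeta^2}\Lambda^{s_0+\zeta(s_1-s_0)}\big(\varpi^{a_0+\zeta(a_1-a_0)}f\big)$, paired with a Schwartz function.
\end{proof}

The next lemma is classical. Part (i) is Moser's inequality, see \cite{MB}. Part (ii) follows from the composition and Sobolev continuity theorems for pseudodifferential operators \cite[Section 18.1]{Ho}, whose bounds involve finitely many seminorms, and from mollification of $a$.

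\begin{lemma}\label{calc}
{\rm (i)} $\|\nabla^if\,\nabla^jg\|\lesssim\|f\|_{L^\infty}\|g\|_{H^{i+j}}+\|g\|_{L^\infty}\|f\|_{H^{i+j}}$.

{\rm (ii)} There is an absolute integer $k_0$ such that, for $\ell,s\in\frac12\mathbb Z\cap[-3,3]$, every multiplier $P=p(D)$ of order $\ell$ and every scalar function $a$,
\begin{align*}
\|af\|_{H^s}+\|[P,a]f\|_{H^{s-\ell+1}}&\lesssim\|a\|_{W^{k_0,\infty}}\|f\|_{H^s},\\
\Big\|[P,a]f+i\sum_j\partial_ja\,(\partial_jp)(D)f\Big\|_{H^{s-\ell+2}}&\lesssim\|a\|_{W^{k_0,\infty}}\|f\|_{H^s}.
\end{align*}
\end{lemma}

From it we derive a bound for first-order terms by the local smoothing quantity
$$
\mathcal D(f)=\|\varphi\nabla\Lambda^{-\frac12}f\|^2+\tau^{-1}\|f\|^2 .
$$

\begin{lemma}\label{first}
Let $P$ and $Q$ be multipliers of orders $1$ and $0$, and let $|a|_{k_0}\le\varphi^2$. Then for $f,g\in H^1$
$$
|\ip{aPf}{Qg}|\lesssim\mathcal D(f)+\mathcal D(g).
$$
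\end{lemma}
\begin{proof}
The multipliers $P_1=\Lambda^{-1/2}P$ and $Q_1=\Lambda^{1/2}Q$ have order $\frac12$, and
$$
\ip{aPf}{Qg}=\ip{aP_1f}{Q_1g}+\ip{[a,\Lambda^{\frac12}]P_1f}{Qg}.
$$
The last term is $O(\tau^{-1}\|f\|\|g\|)$ by Lemma \ref{calc}. The first is at most $\|\varphi P_1f\|\|\varphi Q_1g\|$ in modulus. Write
$$
P_1=P_1\Lambda^{-2}-\sum_jT_j\,\partial_j\Lambda^{-\frac12},\qquad T_j=P_1\Lambda^{-\frac32}\partial_j .
$$
Each $T_j$ has order $0$, and $\|\varphi\|_{W^{k_0,\infty}}\lesssim\tau^{-1/2}$. Hence $[\varphi,T_j]$ maps $H^{-1}$ to $L^2$ with norm $O(\tau^{-1/2})$, and $\|\varphi P_1f\|^2\lesssim\mathcal D(f)$. The same argument applies to $Q_1g$.
\end{proof}

We turn to the linear part of \eqref{sys}. Let $S(t)$ be its solution operator composed with $\PP$. For $\sigma=\pm1$ the matrices $\Pi_\sigma(\xi)=\frac12\big(\PP(\xi)+i\sigma\rho^{-1}\xi\times\big)$ are mutually orthogonal projections with sum $\PP(\xi)$, and $\curl$ acts on the range of $\Pi_\sigma$ as $\sigma\rho$. So $S(t)$ has the symbol
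\begin{equation}\label{symbol}
\sum_{\sigma=\pm1}e^{-i\sigma tr\xi_3}e^{-\eta t\rho^2}M_\sigma(t)\otimes\Pi_\sigma(\xi),
\end{equation}
where, with $\mu=\nu-\eta\in[\nu/2,\nu]$,
$$
M_\sigma(t)=e^{tA},\qquad
A=\begin{pmatrix}-\mu\rho^2+i\sigma r\xi_3&i\xi_3\\ i\xi_3&-i\sigma(\rho-r)\xi_3\end{pmatrix}.
$$
We drop the index $\sigma$ from $M$. The damping rate is $d=\xi_3^2\rho^2/(\xi_3^2+\rho^4)$. It satisfies
\begin{equation}\label{d}
\tfrac12\min\{\rho^2,\xi_3^2\rho^{-2}\}\le d\le\min\{\rho^2,\xi_3^2\rho^{-2}\}\le1,\qquad |\xi_3|\le\jb\rho\sqrt d .
\end{equation}
In particular, for each $c>0$,
\begin{equation}\label{split}
e^{-ctd}\lesssim e^{-c\tau d}\le\mathbf 1_{\{\rho\le1\}}e^{-\frac c2\tau\rho^2}+e^{-\frac c2\tau\xi_3^2/\rho^2}.
\end{equation}

\begin{lemma}\label{sym}
For $j=0,1,2$ and $t>0$,
$$
|\partial_{\xi_3}^jM(t)|\lesssim\Big(\frac{\jb\rho^2\sqrt t}{\rho}\Big)^je^{-ctd},\qquad
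|M_{11}(t)|+|M_{12}(t)|\lesssim\frac{e^{-ctd}}{\rho\sqrt t}.
$$
\end{lemma}
\begin{proof}
We use a compensated energy, as in \cite{UKS}. If $\dot X=AX$, then
\begin{align*}
\ddt|X|^2&=-2\mu\rho^2|X_1|^2,\\
\ddt\operatorname{Im}(X_1\overline X_2)&=\xi_3(|X_2|^2-|X_1|^2)+O(\rho^2|X_1||X_2|).
\end{align*}
Put $\kappa=\xi_3\rho^2/(\xi_3^2+\rho^4)$. Then $|\kappa|\le\frac12$, $\kappa\xi_3=d\le\rho^2$ and $|\kappa|\rho\le\sqrt d$. For small $c_1>0$, the quantity $|X|^2-c_1\kappa\operatorname{Im}(X_1\overline X_2)$ is thus comparable to $|X|^2$, and its derivative is at most $-\frac{c_1}2d|X|^2$. Hence $|M(t)|\lesssim e^{-2ctd}$ for some $0<c\le\nu/8$.

Inserting this in Duhamel's formula for $X_1$ and using \eqref{d}, we find
$$
|M_{11}|+|M_{12}|\lesssim e^{-\mu t\rho^2}+\min\{1,|\xi_3|\rho^{-2}\}e^{-2ctd}\lesssim\rho^{-1}\beta(t)e^{-ctd},
$$
where
$$
\beta(t)=\rho e^{-ct\rho^2}+\sqrt d\,e^{-ctd},\qquad \beta(t)\lesssim t^{-\frac12},\qquad\int_0^\infty\beta^2\dd t\lesssim1 .
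$$
This proves the second estimate. Since $A$ is symmetric, $M_{21}=M_{12}$.

Let primes denote $\xi_3$ derivatives. Then $|A'|\lesssim\jb\rho$, $|A''|\lesssim1$ and
$$
|A'_{22}|=\rho-r+\xi_3^2/\rho\le2|\xi_3|\le2\jb\rho\sqrt d .
$$
In the product $M(t_1)A'M(t_2)$, every other entry of $A'$ meets the first column of $M(t_1)$ or the first row of $M(t_2)$. Therefore
\begin{equation}\label{MAM}
|M(t_1)A'M(t_2)|\lesssim\jb\rho^2\rho^{-1}\big(\beta(t_1)+\beta(t_2)\big)e^{-c(t_1+t_2)d}.
\end{equation}
With integrals over nonnegative $t_i$, we have
\begin{align*}
M'(t)&=\int_{t_1+t_2=t}M(t_1)A'M(t_2),\\
M''(t)&=\int_{t_1+t_2=t}M(t_1)A''M(t_2)+2\iint_{t_1+t_2+t_3=t}M(t_1)A'M(t_2)A'M(t_3).
\end{align*}
The bound for $M'$ follows from \eqref{MAM} and $\int_0^t\beta\lesssim\sqrt t$. The first term of $M''$ is $O(te^{-ctd})$. In the second we write $M(t_2)=M(t_2/2)^2$ and use \eqref{MAM} twice. This gives the bound for $M''$, because the integral of $\beta(t_1)^2+\beta(t_2/2)^2+\beta(t_3)^2$ over the simplex is $O(t)$.
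\end{proof}

The following dispersive estimate gives the rate $t^{-1}$ with a horizontal exponent larger than one.

\begin{lemma}\label{disp}
For all $t\ge0$ and $x\in\R^3$,
$$
|S(t)f(x)|\lesssim\tau^{-1}\int_\R\Big\langle\frac{x_3-x_3'}{\tau}\Big\rangle^{-\frac53}\|(\Lambda^{10}f)(\cdot,x_3')\|_{L^{6/5}(\R^2)}\dd x_3' .
$$
\end{lemma}
\begin{proof}
Let $K(t,x)$ be the kernel of $\Lambda^{-10}S(t)$. By H\"older's inequality it suffices to show
\begin{equation}\label{K}
\|K(t,\cdot,x_3)\|_{L^6(\R^2)}\lesssim\tau^{-1}\jb y^{-\frac53}.
\end{equation}
Write $\xi_h=r(\cos\phi,\sin\phi)$. By \eqref{symbol}, each entry of $\widehat K$ is a finite sum of terms $e^{in\phi}e^{-i\sigma\tau r\xi_3}a(t,r,\xi_3)$ with $|n|\le2$. Here $a$ is the product of $\jb\rho^{-10}e^{i\sigma r\xi_3}e^{-\eta t\rho^2}$, an entry of $M$, and a polynomial in $(r/\rho,\xi_3/\rho)$. Lemma \ref{sym} gives
$$
|\partial_{\xi_3}^ja|\lesssim(\sqrt\tau/r)^j\jb r^{-4}\jb{\xi_3}^{-2}e^{-c\tau d},\qquad j=0,1,2 .
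$$
Integration in $\phi$ produces a Bessel function of $r|x_h|$. It is $O(\jb{r|x_h|}^{-1/2})$, so its $L^6(\R^2)$ norm is $O(r^{-1/3})$. In $\xi_3$ we either integrate directly or integrate by parts twice. By Minkowski's inequality,
\begin{equation}\label{K2}
\|K(t,\cdot,x_3)\|_{L^6}\lesssim\sum_{\sigma=\pm1}\int_0^\infty\frac{r^{\frac23}\jb r^{-4}I(r)}{\jb{\sqrt\tau\,r(y-\sigma r)}^2}\dd r,\qquad
I(r)=\int_\R\frac{e^{-c\tau d}}{\jb{\xi_3}^2}\dd\xi_3 .
\end{equation}
We use \eqref{split} and separate $|\xi_3|\le r$ from $|\xi_3|\ge r$. With a smaller $c$,
$$
I(r)\lesssim\tau^{-\frac12}e^{-c\tau r^2}+r\tau^{-\frac12}+e^{-c\tau}
\lesssim\min\big\{r\tau^{-\frac12}+(r\tau)^{-1},\ \jb r\tau^{-\frac12}\big\}.
$$
In \eqref{K2}, the term $(r\tau)^{-1}$ contributes $O(\tau^{-1})$. The term $r\tau^{-1/2}$ contributes $O(\tau^{-1}R^{2/3}\jb R^{-4})$ on $R\le r\le2R$, which is summable over dyadic $R$. This proves \eqref{K} for $|y|\le2$.

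For $|y|\ge2$ we use $I\lesssim\jb r\tau^{-1/2}$. The regions $r\le|y|/2$ and $r\ge|y|/2$ contribute at most constant multiples of
\begin{align*}
\tau^{-\frac12}\int_0^\infty r^{\frac23}\jb{\sqrt\tau\,ry}^{-2}\dd r&\lesssim\tau^{-\frac43}|y|^{-\frac53},\\
\tau^{-\frac12}|y|^{-\frac73}\int_\R\jb{\sqrt\tau(y-\sigma r)}^{-2}\dd r&\lesssim\tau^{-1}|y|^{-\frac73},
\end{align*}
respectively. This completes the proof of \eqref{K}.
\end{proof}

For a pair $U=(U_1,U_2)$ of vector fields, set
$$
\|U\|_{(0)}=\|U\|_{\dot H^{-1}}+\|U\|_{H^1},\qquad \|U\|_{(1)}=\|U_1\|_{H^1}+\|\partial_3U_2\|_{H^1}.
$$

\begin{lemma}\label{L2}
For $j=0,1$,
$$
\|S(t)f\|_{(j)}\lesssim\tau^{-\frac14-\frac j2}\big(\|\Lambda^{10}f\|_Z+\|f\|_{L^1}\big).
$$
If $f=\dv\mathcal T$, then also
$$
\|S(t)f\|_{(j)}\lesssim\tau^{-\frac j2}\Big(\tau^{-\frac14}\|\Lambda^{10}f\|_Z+\min\big\{\tau^{-\frac34}\|\mathcal T\|_{L^1},\|\mathcal T\|\big\}\Big).
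$$
\end{lemma}
\begin{proof}
Lemma \ref{sym}, \eqref{d} and \eqref{split} give
$$
\tau^{\frac j2}\|S(t)f\|_{(j)}\lesssim\|\rho^{-1}e^{-c\tau\rho^2}\widehat f\|+\|\rho^{-1}\jb\rho^3e^{-c\tau\xi_3^2/\rho^2}\widehat f\| .
$$
The first term is bounded by $C\tau^{-1/4}\|f\|_{L^1}$. If $f=\dv\mathcal T$, it is bounded by both $C\tau^{-3/4}\|\mathcal T\|_{L^1}$ and $C\|\mathcal T\|$.

For the second term let $\Phi(\xi_h)=\sup_{\xi_3}\jb\rho^{10}|\widehat f(\xi)|$. The Minkowski and Hausdorff--Young inequalities give $\|\Phi\|_{L^6(\R^2)}\lesssim\|\Lambda^{10}f\|_Z$. The substitution $\xi_3=r\tan\phi$ shows that
$$
\int_\R\rho^{-2}e^{-2c\tau\xi_3^2/\rho^2}\dd\xi_3\lesssim r^{-1}\tau^{-\frac12}.
$$
So the square of the second term is at most $C\tau^{-1/2}\int_{\R^2}r^{-1}\jb r^{-14}\Phi^2\dd\xi_h$. Since $r^{-1}\jb r^{-14}\in L^{3/2}(\R^2)$, H\"older's inequality finishes the proof.
\end{proof}

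The non-resistive solution will be obtained as a limit, so we need local existence only for $\eta>0$.

\begin{lemma}\label{local}
Let $0<\eta\le\nu/2$ and $N\ge4$, and let $V_0\in H^N$ be divergence-free with $x_3V_0\in L^2$. Then \eqref{sys} has a solution on a maximal interval $[0,T^*)$ such that, for every $T<T^*$,
$$
V\in C([0,T];H^N)\cap L^2(0,T;H^{N+1}),\qquad x_3V\in C([0,T];L^2)\cap L^2(0,T;H^1).
$$
If $T^*<\infty$, then $\|V(t)\|_{H^N}$ is unbounded on $[0,T^*)$.
\end{lemma}
\begin{proof}
The unweighted statements follow from the energy method of \cite{CDL}. The terms due to $e_3$ are skew-adjoint with constant coefficients, and $(\partial^\alpha J\times b)\cdot\partial^\alpha J=0$. Hence the Fourier truncations of \eqref{sys} satisfy
$$
\ddt\|V\|_{H^N}^2+2\eta\|\nabla V\|_{H^N}^2\lesssim\|V\|_{H^N}^2\|\nabla V\|_{H^N}.
$$
This gives a solution for a time depending only on $\eta$, $N$ and $\|V_0\|_{H^N}$. It is continuous in $H^N$ because $\partial_tV\in L^2_tH^{N-1}$.

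For the weight, let $\chi=x_3\jb{x_3/R}^{-1}$ with $R\ge1$, so that $|\chi'|+|\chi''|\lesssim1$. Test \eqref{sys} with $\chi^2V$. The commutators of $\chi$ with the linear terms are $O(\|V\|_{H^1})$ in $L^2$. The nonlinear terms are
\begin{equation}\label{conv}
\PP G_1=b\cdot\nabla b-u\cdot\nabla u-\nabla q,\qquad \curl G_2=b\cdot\nabla(u-J)-(u-J)\cdot\nabla b,
\end{equation}
with $\|q\|\lesssim\||V|^2\|$. We integrate by parts in the terms $\nabla q$ and $J\cdot\nabla b$. All the others contain an undifferentiated factor $V$. Thus on $[0,T]$
$$
\ddt\|\chi V\|^2+2\eta\|\nabla(\chi V)\|^2\le C_T(1+\|\chi V\|^2),
$$
where $C_T$ depends on $\sup_{[0,T]}\|V\|_{H^N}$ but not on $R$. Letting $R\to\infty$ gives $x_3V\in L^\infty_tL^2\cap L^2_tH^1$.

Finally, $G_1=\dv(b\otimes b-u\otimes u)-\frac12\nabla(|b|^2-|u|^2)$, and the symbol of $[x_3,\PP]$ is $O(\rho^{-1})$. Therefore
\begin{equation}\label{xP}
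\|[x_3,\PP]G_1\|\lesssim\|V\|_{L^\infty}\|V\| .
\end{equation}
The equations now give $\partial_t(x_3V)\in L^2_tH^{-1}$, whence $x_3V\in C_tL^2$.
\end{proof}

\section{Energy Estimates and Proof of the Main Result}

\subsection{The energy framework}

With $k_0$ from Lemma \ref{calc}, fix
$$
k=k_0+3,\qquad m=k+11,\qquad \theta=\frac1{48},\qquad N\ge N_0=48(5m+7).
$$
Until Section \ref{final} we assume $0<\eta\le\nu/2$ and \eqref{data}, and $V$ is the solution of Lemma \ref{local}. For $T<T^*$ define
\begin{equation}\label{E}
\begin{aligned}
E_0(T)&=\sup_{0\le t\le T}\tau^{\frac12}\big(\|V\|_{\dot H^{-1}}+\|V\|_{H^1}\big)^2,\\
E_1(T)&=\sup_{0\le t\le T}\tau^{\frac32}\big(\|u\|_{H^1}+\|\partial_3b\|_{H^1}\big)^2,\\
E_2(T)&=\sup_{0\le t\le T}\tau^2\big\|\jb y^{\frac32}|V|_k\big\|_{L^\infty}^2,\\
E_3(T)&=\sup_{0\le t\le T}\tau^{-\frac12}\|LV\|_{H^{-1}}^2,\\
E_4(T)&=\sup_{0\le t\le T}\tau^{-\frac12}\|V\|_{H^N}^2,
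\end{aligned}
\end{equation}
and let $E=E_0+\dots+E_4$. We omit the argument $T$ and write $\delta=E_2^{1/2}$, so that
\begin{equation}\label{pt}
|V|_k\le\delta\varphi^2\le\delta\tau^{-1}\qquad\text{on }[0,T]\times\R^3 .
\end{equation}

Lemma \ref{interp} with $\vartheta=\frac1{30}$ gives $\|\jb x^{29/10}V_0\|_{H^m}\lesssim\epsilon$. Also $\jb x^{-a}\in L^2_vL^3_h$ for $a>\frac76$, and $\frac{29}{10}-\frac53>\frac76$. By the H\"older and Sobolev inequalities,
\begin{equation}\label{init}
\big\|\jb{x_3}^{\frac53}|V_0|_m\big\|_Z+\|V_0\|_{L^1}\lesssim\epsilon,\qquad E(0)\lesssim\epsilon^2 .
\end{equation}
With $G=(G_1,G_2)$, Duhamel's formula reads
\begin{equation}\label{Duh}
V(t)=S(t)V_0+\int_0^tS(t-t')\mathcal N(t')\dd t',\qquad \mathcal N=(G_1,\curl G_2)=\dv\mathcal T,
\end{equation}
where $|\mathcal T|\lesssim|V||V|_1$.

The function $E$ is finite and continuous on $[0,T^*)$. For $E_1,E_3,E_4$ this follows from Lemma \ref{local}. For $E_0$ we note in addition that $\partial_tV$ is the divergence of an element of $C_tL^2$. For $E_2$, Lemma \ref{interp} shows that $\jb{x_3}^{5/6}V$ is bounded in $H^{m+2}$, locally in time. Then $\jb{x_3}^{5/3}|G|_m$ is locally bounded in $Z$. By \eqref{init}, \eqref{Duh} and Lemma \ref{disp}, $\jb{x_3}^{5/3}|V|_k$ is locally bounded in $L^\infty$. Continuity of $E_2$ follows, since $V\in C_tW^{k,\infty}$ and $\frac32<\frac53$.

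\subsection{A priori estimates}

We first show that the nonlinearity is integrable in time in $Z$.

\begin{lemma}\label{lemG}
For $0\le t\le T$ we have
$$
\big\|\jb y^{\frac32}|G(t)|_m\big\|_Z\lesssim E\,\tau^{-1-\theta}.
$$
\end{lemma}
\begin{proof}
Let $\Gamma=(\tau^{-1}Lb,\,u,\,yu)$ and $\widetilde V=\jb y^{3/4}V$. By \eqref{null}, both $G$ and $yG$ are bilinear expressions in $\Gamma$ and $(V,\nabla V)$ with constant coefficients. Hence $\jb y|G|_m\lesssim|\Gamma|_m|V|_{m+1}$. Since $\frac12+\theta\le\frac34$, H\"older's inequality gives
\begin{equation}\label{G1}
\big\|\jb y^{\frac32}|G|_m\big\|_Z\lesssim\|\jb y^{-\theta}\Gamma\|_{H^m}\,\big\||\widetilde V|_{m+1}\big\|_{L^2_vL^3_h}.
\end{equation}

\noindent{\bf Estimate of $\Gamma$:}
The identity $yV=\curl V+\tau^{-1}LV$ and \eqref{E} give
$$
\|\Gamma\|_{H^{-1}}\lesssim E^{\frac12}\tau^{-\frac34},\qquad\|\jb y^{-1}\Gamma\|_{H^{N-1}}\lesssim\|V\|_{H^N}\le E^{\frac12}\tau^{\frac14}.
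$$
By Lemma \ref{interp},
\begin{equation}\label{G2}
\|\jb y^{-\theta}\Gamma\|_{H^{\theta N-1}}\lesssim E^{\frac12}\tau^{-\frac34+\theta}.
\end{equation}

\noindent{\bf Estimate of $\widetilde V$:}
The same identity gives $\|\jb yV\|_{H^{-1}}\lesssim E^{1/2}\tau^{-1/4}$. Interpolating with $\|V\|_{H^{N-1}}$, we obtain
$$
\|\widetilde V\|_{H^{\theta N-1}}\lesssim\|\jb y^{1-\theta}V\|_{H^{\theta N-1}}\lesssim E^{\frac12}\tau^{-\frac14+\theta}.
$$
By \eqref{pt}, $\|\widetilde V\|_{L^2_vL^\infty_h}\le\delta\tau^{-1}\|\jb y^{-3/4}\|_{L^2(\dd x_3)}\lesssim E^{1/2}\tau^{-1/2}$. Therefore
$$
\|\widetilde V\|_{L^2_vL^3_h}\le\|\widetilde V\|^{\frac23}\|\widetilde V\|_{L^2_vL^\infty_h}^{\frac13}\lesssim E^{\frac12}\tau^{-\frac13+\theta}.
$$
Split $\widetilde V$ smoothly at the frequency $R=\tau^{\theta/(m+1)}$. We use Young's convolution inequality for the low part and $H^1\subset L^2_vL^3_h$ for the high part. Since $\theta N-m-3\ge4(m+1)$ and $4\theta=\frac1{12}$,
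\begin{equation}\label{G3}
\big\||\widetilde V|_{m+1}\big\|_{L^2_vL^3_h}\lesssim R^{m+1}\|\widetilde V\|_{L^2_vL^3_h}+R^{m+3-\theta N}\|\widetilde V\|_{H^{\theta N-1}}\lesssim E^{\frac12}\tau^{-\frac13+2\theta}.
\end{equation}
The lemma follows from \eqref{G1}--\eqref{G3}, because $-\frac{13}{12}+3\theta=-1-\theta$.
\end{proof}

The three decay functionals can now be estimated with no loss in the rates.

\begin{lemma}\label{lemdecay}
We have $E_0+E_1+E_2\lesssim\epsilon^2+E^2$. Moreover,
\begin{equation}\label{corr}
\|V(t)-S(t)V_0\|\lesssim E\,\tau^{-\frac14},\qquad 0\le t\le T.
\end{equation}
\end{lemma}
\begin{proof}
For $0\le t'\le t$ put $\tau'=1+t'$ and $\tau''=1+t-t'$. Recall that $\Lambda^{10}$ is a differential operator and that $m=k+11$.

\noindent{\bf Estimate of $E_0$ and $E_1$:}
By \eqref{E}, $\|\mathcal T(t')\|_{L^1}\lesssim E(\tau')^{-1/2}$ and $\|\mathcal T(t')\|\lesssim E(\tau')^{-5/4}$. We apply Lemma \ref{L2} in \eqref{Duh}, using the first bound on $[0,t/2]$ and the second on $[t/2,t]$. With Lemma \ref{lemG}, this gives for $j=0,1$
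\begin{align*}
\|V(t)-S(t)V_0\|_{(j)}\lesssim{}&E\int_0^t(\tau'')^{-\frac14-\frac j2}(\tau')^{-1-\theta}\dd t'
+E\int_0^{t/2}(\tau'')^{-\frac34-\frac j2}(\tau')^{-\frac12}\dd t'\\
&+E\int_{t/2}^t(\tau'')^{-\frac j2}(\tau')^{-\frac54}\dd t'
\lesssim E\,\tau^{-\frac14-\frac j2}.
\end{align*}
This contains \eqref{corr}. Lemma \ref{L2} and \eqref{init} also give $\|S(t)V_0\|_{(j)}\lesssim\epsilon\tau^{-1/4-j/2}$.

\noindent{\bf Estimate of $E_2$:}
Since $\tau',\tau''\le\tau$, we have $\jb{x_3/\tau}\lesssim\jb{(x_3-x_3')/\tau''}\jb{x_3'/\tau'}$. Apply Lemma \ref{disp} to the derivatives of \eqref{Duh} of order at most $k$. By \eqref{init} and Lemma \ref{lemG},
$$
\jb y^{\frac32}|V(t,x)|_k\lesssim\epsilon\tau^{-1}+E\int_0^t(\tau'')^{-1}(\tau')^{-1-\theta}\dd t'\lesssim(\epsilon+E)\tau^{-1}.
$$
This completes the proof.
\end{proof}

Next we estimate the good unknown through its own equation.

\begin{lemma}\label{lemL}
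If $\delta$ is sufficiently small, then $E_3\lesssim\epsilon^2+E_0+E_1$.
\end{lemma}
\begin{proof}
Write $W=(z,w)=(Lu,Lb)$ and $\gamma=(E_0+E_1)^{1/2}$. We have
\begin{gather*}
\partial_tL=L\partial_t-\curl,\qquad L\partial_3=\partial_3L-1,\qquad L\Delta=\Delta L-2\partial_3,\\
L\curl=\curl L-e_3\times,\qquad L\PP=\PP L+[x_3,\PP].
\end{gather*}
In the equation for $w$, the term $-J$ from the time derivative cancels the term $+J$ from $-L\partial_3\curl b$. We obtain
\begin{align*}
\partial_tz&=\nu\Delta z+\partial_3w-b+\PP LG_1+R_1,\\
\partial_tw&=\eta\Delta w+\partial_3z-\partial_3\curl w+\curl L(u\times b)-\curl L(J\times b)+R_2,
\end{align*}
where
$$
R_1=-\omega-2\nu\partial_3u+[x_3,\PP]G_1,\qquad R_2=-u+e_3\times\partial_3b-2\eta\partial_3b-e_3\times G_2 .
$$
Let $\psi=\Lambda^{-2}w$, so that $\|\psi\|_{H^1}=\|w\|_{H^{-1}}$. Testing with $\Lambda^{-2}W$ gives
$$
\frac12\ddt\|W\|_{H^{-1}}^2+\nu\|\nabla z\|_{H^{-1}}^2\le I_1+I_2+I_3,
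$$
with
\begin{align*}
I_1&=\ip{R_1-b}{\Lambda^{-2}z}+\ip{R_2}{\psi},\\
I_2&=\ip{\PP LG_1}{\Lambda^{-2}z}+\ip{L(u\times b)}{\curl\psi},\\
I_3&=-\ip{\curl L(J\times b)}{\psi}.
\end{align*}

\noindent{\bf Estimate of $I_1$:}
By \eqref{xP}, \eqref{E} and \eqref{pt}, $\|R_1\|+\|R_2\|\lesssim\gamma\tau^{-3/4}$. For the term $b$ we use $\|b\|_{\dot H^{-1}}\le\gamma\tau^{-1/4}$. Thus
$$
|I_1|\lesssim\gamma\tau^{-\frac34}\|W\|_{H^{-1}}+\gamma\tau^{-\frac14}\|\nabla z\|_{H^{-1}}.
$$

\noindent{\bf Estimate of $I_2$:}
The identities \eqref{null} imply
\begin{equation}\label{Lnull}
L\big((\curl f)\times f\big)=(\curl f)\times Lf+\curl(Lf\times f).
\end{equation}
Multiplication by a $W^{1,\infty}$ function is bounded on $H^{-1}$. Hence \eqref{Lnull} and \eqref{pt} give $\|LG_1\|_{H^{-2}}\lesssim\delta\tau^{-1}\|W\|_{H^{-1}}$. Moreover,
$$
L(u\times b)=z\times b+\tau\,\omega\times b-\tau\curl(u\times b),
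$$
so $\|L(u\times b)\|\lesssim\delta\tau^{-1}\|z\|+\delta\|u\|_{H^1}$. Since $\|z\|^2=\|z\|_{H^{-1}}^2+\|\nabla z\|_{H^{-1}}^2$,
$$
|I_2|\lesssim\delta\tau^{-1}\|W\|_{H^{-1}}\big(\|W\|_{H^{-1}}+\|\nabla z\|_{H^{-1}}\big)+\gamma\tau^{-\frac34}\|W\|_{H^{-1}}.
$$

\noindent{\bf Estimate of $I_3$:}
This term must be bounded without any dissipation. Since $\dv w=b_3$, we have $\curl\curl\psi=w-\psi+\nabla\Lambda^{-2}b_3$. By \eqref{Lnull},
$$
I_3=-\ip{w\cdot\nabla J-J\cdot\nabla w+b_3J}{\psi}-\ip{w\times b}{w-\ps i+\nabla\Lambda^{-2}b_3}.
$$
The two terms of highest order are
$$
\ip{w\times b}{w}=0,\qquad \ip{J\cdot\nabla w}{\psi}=\ip{\Delta\psi}{J\cdot\nabla\psi}=-\sum_i\ip{\partial_i\psi}{\partial_iJ\cdot\nabla\psi}.
$$
The others are estimated by the duality between $H^{-1}$ and $H^1$. Therefore
$$
|I_3|\lesssim\|b\|_{W^{3,\infty}}\|w\|_{H^{-1}}\big(\|w\|_{H^{-1}}+\|b\|\big)\lesssim\delta\tau^{-1}\|W\|_{H^{-1}}^2+\gamma\tau^{-\frac34}\|W\|_{H^{-1}}.
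$$

For small $\delta$, these bounds and Young's inequality yield
$$
\ddt\|W\|_{H^{-1}}^2\le\frac1{4\tau}\|W\|_{H^{-1}}^2+C\gamma^2\tau^{-\frac12}.
$$
Multiplying by $\tau^{-1/4}$ and integrating, we get $\|W\|_{H^{-1}}^2\lesssim(\epsilon^2+\gamma^2)\tau^{1/2}$.
\end{proof}

It remains to control the highest derivatives. This is where the decay in $y$ in \eqref{pt} is essential.

\begin{lemma}\label{lemtop}
If $\delta$ is sufficiently small, then $\|V(t)\|_{H^N}^2\lesssim\epsilon^2\tau^{C\delta}$ on $[0,T]$. In particular $E_4\lesssim\epsilon^2$.
\end{lemma}
\begin{proof}
Let $K_0\ge1$ be a constant to be chosen, and set
$$
F(t,x_3)=K_0\delta\int_0^y\jb s^{-\frac32}\dd s .
$$
Primes now denote $x_3$ derivatives. Then $F'=K_0\delta\varphi^2$, $\partial_tF=-yF'$, $|F''|+|F'''|\lesssim F'$, and
\begin{equation}\label{F}
\|F\|_{W^{k,\infty}}\lesssim K_0\delta,\qquad\|F'\|_{W^{k,\infty}}+\|\partial_tF\|_{W^{k,\infty}}\lesssim K_0\delta\tau^{-1}.
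\end{equation}
For a real function $a$, define the symmetric operator
$$
\mathcal M_a=\tfrac12\Lambda^{-\frac12}\big(a\curl+\curl\circ\,a\big)\Lambda^{-\frac12}.
$$
We have $[\partial_j,\mathcal M_a]=\mathcal M_{\partial_ja}$, and Lemma \ref{calc} gives
\begin{equation}\label{M}
\|\mathcal M_af\|+\|\mathcal M_af-a\curl\Lambda^{-1}f\|_{H^1}\lesssim\|a\|_{W^{k,\infty}}\|f\| .
\end{equation}
We assume that $K_0\delta\le1$ is so small that $\|\mathcal M_F\|_{L^2\to L^2}\le\frac14$. The constants below are then independent of $K_0$. The modified energy is
$$
\mathcal E=\|V\|^2+\sum_{|\alpha|=N}\ip{(1-\mathcal M_F)\partial^\alpha V}{\partial^\alpha V}\approx\|V\|_{H^N}^2 .
$$
Its first term satisfies $\ddt\|V\|^2=-2\nu\|\nabla u\|^2-2\eta\|\nabla b\|^2$.

Fix $|\alpha|=N$. Put $(v,f)=\partial^\alpha(u,b)$ and $\mathcal H=B\cdot\nabla\curl$. Call $X$ a \emph{first-order term} if it is a finite sum of expressions $aP\partial^\beta b$, where $|\beta|=N$, $P$ is a multiplier of order one, and $a$ is a component of $u$ or of $\nabla b$. We differentiate \eqref{sys}, using \eqref{conv} and $\PP G_1=\PP\dv(b\otimes b-u\otimes u)$. This gives
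\begin{align*}
\partial_tv&=\nu\Delta v+\partial_3f+\dv R_3,\\
\partial_tf&=\eta\Delta f+\partial_3v-\mathcal Hf+X+R_4 .
\end{align*}
Here the first-order term $X$ collects the products with exactly $N+1$ derivatives on one factor $b$. The remaining products from the Hall term are $\nabla^ib\,\nabla^{N+2-i}b$ with $2\le i\le N$. So Lemma \ref{calc}(i) and \eqref{pt} give
$$
\|R_3\|\lesssim\delta\tau^{-1}\|V\|_{H^N},\qquad\|R_4\|\lesssim\delta\tau^{-1}\big(\|V\|_{H^N}+\|\nabla u\|_{H^N}\big).
$$
Since $\eta>0$, we have $(v,f)\in L^2_tH^1$ and $\partial_t(v,f)\in L^2_tH^{-1}$. The identities below are therefore justified by mollification. The time derivative of the term of index $\alpha$ in $\mathcal E$ is $N_1+N_2+N_3$, where
\begin{align*}
N_1={}&2\ip{\nu\Delta v+\partial_3f+\dv R_3}{(1-\mathcal M_F)v}+2\ip{\eta\Delta f+\partial_3v+R_4}{(1-\mathcal M_F)f}\\
&-\ip{\mathcal M_{\partial_tF}\partial^\alpha V}{\partial^\alpha V},\\
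N_2={}&2\ip{X}{(1-\mathcal M_F)f}-2\ip{\mathcal Hf}{f}+2\ip{(\mathcal H-\Lambda^{\frac12}\mathcal H\Lambda^{-\frac12})f}{\mathcal M_Ff},\\
N_3={}&2\ip{\Lambda^{\frac12}\mathcal H\Lambda^{-\frac12}f}{\mathcal M_Ff}.
\end{align*}

\noindent{\bf Estimate of $N_1$:}
The terms containing $\partial_3f$ and $\partial_3v$ add up to $2\ip{\mathcal M_{F'}f}{v}$. Next, by \eqref{F} and \eqref{M},
\begin{align*}
2\ip{\Delta v}{(1-\mathcal M_F)v}&=-2\ip{\nabla v}{(1-\mathcal M_F)\nabla v}+2\ip{\partial_3v}{\mathcal M_{F'}v}\\
&\le-\|\nabla v\|^2+CK_0\delta\tau^{-1}\|v\|^2,
\end{align*}
and the same holds for $f$. We integrate by parts in the term with $R_3$ and use \eqref{F} and \eqref{M} for the rest. This gives
\begin{equation}\label{N1}
N_1\le-\nu\|\nabla v\|^2+C\delta\tau^{-1}\|V\|_{H^N}\|\nabla u\|_{H^N}+CK_0\delta\tau^{-1}\|V\|_{H^N}^2 .
\end{equation}

\noindent{\bf Estimate of $N_2$:}
Put $\mathcal D_N=\sum_{|\beta|=N}\mathcal D(\partial^\beta b)$. Every first-order term $X$ satisfies
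\begin{equation}\label{X}
|\ip Xf|+|\ip{X}{\mathcal M_Ff}|\lesssim\delta\,\mathcal D_N .
\end{equation}
Indeed, its coefficients obey $|a|_{k_0}+|Fa|_{k_0}\lesssim\delta\varphi^2$. So Lemma \ref{first} bounds $\ip Xf$ and $\ip{FX}{\curl\Lambda^{-1}f}$. By \eqref{M}, the remainder is at most $C\|X\|_{H^{-1}}\|f\|\lesssim\delta\tau^{-1}\|\nabla^Nb\|^2$.

Since $\dv B=0$, integration by parts gives
$$
2\ip{\mathcal Hf}{f}=-\sum_j\ip{\nabla b_j\times\partial_jf}{f},
$$
to which \eqref{X} applies. Furthermore,
$$
(\Lambda^{\frac12}\mathcal H\Lambda^{-\frac12}-\mathcal H)f=\sum_j[\Lambda^{\frac12},b_j]\,\partial_j\curl\Lambda^{-\frac12}f .
$$
By Lemma \ref{calc}(ii) with $\ell=\frac12$ and $s=-\frac32$, this is a first-order term plus a function of $L^2$ norm $O(\delta\tau^{-1}\|f\|)$. Hence
\begin{equation}\label{N2}
|N_2|\lesssim\delta\,\mathcal D_N .
\end{equation}

\noindent{\bf Estimate of $N_3$:}
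Let $g=\Lambda^{-1/2}f$ and $h=\curl g$. Then
\begin{align*}
N_3&=\ip{B\cdot\nabla h}{2Fh+F'e_3\times g}\\
&=-\int F'B_3|h|^2\dd x-\int F'h\cdot\big(e_3\times(B\cdot\nabla g)\big)\dd x-\int F''B_3\,h\cdot(e_3\times g)\dd x .
\end{align*}
Since $\dv g=0$, we have $|h|^2=|\nabla g|^2-\sum_{i,j}\partial_i\partial_j(g_ig_j)$. We also have $h\times e_3=\partial_3g-\nabla g_3$. Therefore
\begin{align*}
\int F'|h|^2\dd x&=\int F'|\nabla g|^2\dd x-\int F'''g_3^2\dd x,\\
\int F'h\cdot(e_3\times\partial_3g)\dd x&=\int F'|\partial_3g|^2\dd x+\int F''g_3\,\partial_3g_3\dd x .
\end{align*}
Using $|B-e_3|\le\delta$ and $|F''|+|F'''|\lesssim F'$, we obtain for small $\delta$
\begin{equation}\label{N3}
\begin{aligned}
N_3&\le-(1-C\delta)\int F'|\nabla g|^2\dd x+C\int F'\big(|g||\nabla g|+|g|^2\big)\dd x\\
&\le-\tfrac12K_0\delta\,\mathcal D(f)+CK_0\delta\tau^{-1}\|f\|^2 .
\end{aligned}
\end{equation}

Sum \eqref{N1}, \eqref{N2} and \eqref{N3} over $\alpha$, add the $L^2$ identity, and use Young's inequality. We find
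$$
\ddt\mathcal E+c\|\nabla u\|_{H^N}^2+\big(\tfrac12K_0-C_*\big)\delta\,\mathcal D_N\le CK_0\delta\tau^{-1}\mathcal E,
$$
with $C_*$ independent of $K_0$. Choose $K_0=2C_*+1$, and then $\delta$ small enough for the conditions above. Gr\"onwall's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm}}\label{final}

Let first $0<\eta\le\nu/2$. By Lemmas \ref{lemdecay}--\ref{lemtop} and \eqref{init}, there are $c_0,C_0>0$, independent of $\eta$ and $T$, such that $E(0)\le C_0\epsilon^2$ and
$$
E(T)\le c_0\quad\Longrightarrow\quad E(T)\le C_0\epsilon^2+C_0E(T)^2 .
$$
Choose $\epsilon_0$ with $3C_0\epsilon_0^2\le c_0$ and $9C_0^2\epsilon_0^2\le1$. Then $E(T)\le3C_0\epsilon^2$ implies $E(T)\le2C_0\epsilon^2$. Since $E$ is continuous, the latter bound holds for every $T<T^*$. Lemma \ref{local} gives $T^*=\infty$.

The estimates \eqref{t2}--\eqref{t4} now follow from \eqref{E}, and the second bound in \eqref{t1} follows from Lemma \ref{lemtop}. After decreasing $\epsilon_0$, we also have
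$$
\|V\|_{H^{N-1}}\le\|V\|^{\frac1N}\|V\|_{H^N}^{1-\frac1N}\lesssim\epsilon\,\tau^{-\frac1{4N}+C\epsilon}\lesssim\epsilon .
$$

\noindent{\bf Uniqueness and the case $\eta=0$:}
Let $V$ and $\overline V$ be solutions in the class of the theorem, with the same data and with resistivities $\eta$ and $\overline\eta$. Denote their difference by $V_*=(u_*,b_*)$. The Hall terms contribute to $\frac12\ddt\|V_*\|^2$ the quantity
$$
-\ip{(\curl b_*)\times B+\overline J\times b_*}{\curl b_*}=-\ip{\curl(\overline J\times b_*)}{b_*}=-\ip{b_*\cdot\nabla\overline J}{b_*}.
$$
The other nonlinear terms are those of classical MHD, and they contribute $O(\|\nabla\overline V\|_{L^\infty}\|V_*\|^2)$. Writing $\eta\Delta b-\overline\eta\Delta\overline b=\eta\Delta b_*+(\eta-\overline\eta)\Delta\overline b$, we get
\begin{equation}\label{diff}
\ddt\|V_*\|^2\lesssim\|\overline V\|_{W^{2,\infty}}\|V_*\|^2+|\eta-\overline\eta|\,\|\nabla\overline b\|\,\|\nabla b_*\| .
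\end{equation}
Taking $\eta=\overline\eta\ge0$ proves uniqueness.

For the solutions constructed above, with $\eta,\overline\eta>0$ and $\epsilon_0$ small, \eqref{diff} gives
$$
\ddt\|V_*\|^2\le\frac1{4\tau}\|V_*\|^2+C|\eta-\overline\eta|\,\epsilon^2\tau^{-\frac12}.
$$
Hence $\|V_*\|^2\lesssim|\eta-\overline\eta|\epsilon^2\tau^{1/2}$. The bound on $E_0$ also gives $\|V_*\|^2\lesssim\epsilon^2\tau^{-1/2}$. Taking the geometric mean,
$$
\sup_{t\ge0}\|V^\eta(t)-V^{\overline\eta}(t)\|\lesssim\epsilon\,|\eta-\overline\eta|^{\frac14}.
$$
So $V^\eta$ converges as $\eta\to0$ to a limit $V^0$ that satisfies \eqref{t5}. By \eqref{t1} and interpolation, the convergence holds in $C([0,T];H^{N-1})$ for every $T$. Thus $V^0$ solves \eqref{sys} with $\eta=0$. It inherits \eqref{t1}--\eqref{t4} and \eqref{corr}, the latter with $E\lesssim\epsilon^2$, by pointwise convergence and weak lower semicontinuity.

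\noindent{\bf The lower bound:}
Let $\eta=0$ and fix $\xi_h\ne0$. At $\xi_3=0$ we have $A=\operatorname{diag}(-\nu r^2,0)$. For small $\xi_3$, the eigenvalue $\lambda$ near zero satisfies
$$
\lambda=A_{22}-\frac{\xi_3^2}{\lambda-A_{11}}=-\frac{\xi_3^2}{\nu r^2}+O(|\xi_3|^3),
$$
and its spectral projection tends to $\operatorname{diag}(0,1)$. With $\xi_3=\zeta/\sqrt t$ and $\zeta$ fixed, it follows that
$$
M_\sigma(t)\to\operatorname{diag}\big(0,e^{-\zeta^2/(\nu r^2)}\big)\qquad\text{as }t\to\infty .
$$
Let $b_{\rm lin}$ be the magnetic component of $S(t)V_0$. Since $\widehat V_0$ is continuous, \eqref{symbol}, the orthogonality of $\Pi_{\pm1}$ and Fatou's lemma give
$$
\liminf_{t\to\infty}t^{\frac12}\|b_{\rm lin}(t)\|^2\gtrsim\int_{\R^2}\int_\R e^{-\frac{2\zeta^2}{\nu r^2}}|\widehat b_0(\xi_h,0)|^2\dd\zeta\dd\xi_h\approx\int_{\R^2}r\,|\widehat b_0(\xi_h,0)|^2\dd\xi_h .
$$
Together with \eqref{corr} this yields \eqref{t6}, and Theorem \ref{thm} is proved. \qed

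\end{document}
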